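\documentclass[10pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title[Lattice points in arbitrary convex sets]
{An improved lattice point estimate for arbitrary convex sets in $\R^2$}
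\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Omega\subseteq\R^2$ be a bounded convex set, with no assumption on the smoothness or curvature of its boundary. We prove that the lattice point error of $t\Omega+x$ is $O(t^{25/39+\eps})$ for almost every rotation of $\Z^2$, and $O(t^{5/9+\eps})$ for almost every lattice, uniformly in $x$. The main ingredient is an $L^{12}$ decoupling inequality that holds for every convex curve and reduces to decoupling for the cubic moment curve in the case of a parabola.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

For a bounded convex set $\Omega\subseteq\R^2$ and a lattice $\Lambda$, put
\[
 D(\Omega,\Lambda)=\#(\Omega\cap\Lambda)-|\Omega|/\det\Lambda .
\]
The lattice point problem asks for the exponents $\alpha$ such that
\begin{equation}\label{eq:problem}
 D(t\Omega,\Lambda)=O(t^{\alpha}),\qquad t\to\infty.
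\end{equation}
For $\Lambda=\Z^2$, a square shows that $\alpha=1$ is optimal in general. Van der Corput obtained $\alpha=2/3$ for $C^2$ boundaries with nonzero curvature, and Jarn\'ik's construction \cite{Jar26} shows that this exponent cannot be lowered in that class. Smaller exponents are known under further smoothness. Iwaniec and Mozzochi \cite{IM88} obtained $7/11+\eps$ for the disc, and Huxley \cite{Hux03} obtained $131/208+\eps$ for $C^3$ boundaries with nonzero curvature. For the disc the exponent has recently been brought below $5/8$ \cite{CGZZ26}. See \cite{IKKN} for the history.

The loss caused by flat parts of the boundary disappears after a generic rotation. Randol \cite{Ran69} and Colin de Verdi\`ere \cite{CdV77} proved \eqref{eq:problem} with $\alpha=2/3$ for almost every rotation under finite type assumptions. Brandolini, Colzani, Iosevich, Podkorytov and Travaglini \cite{BCIPT01} extended this, up to a logarithm, to every convex set. Guo \cite{Guo10,Guo15} then passed below $2/3$ when the boundary is smooth. Writing $\rho_\theta$ for the rotation by $\theta$, his result \cite[Theorem~1.4]{Guo15} gives
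\[
 D(t\Omega,\rho_\theta\Z^2)=O(t^{2/3-1/2859+\eps})
 \quad\text{for almost every }\theta .
\]
Its proof applies van der Corput's differencing to the support function and needs higher derivatives. Mean square bounds for rough boundaries were obtained in \cite{ISS05}, and \cite{Sch26} is a recent account of the subject.

These works leave open whether a generic rotation beats the exponent $2/3$ for every convex set. We show that it does, uniformly over translations.

\begin{definition}
Let $\cX$ be the space of lattices in $\R^2$ of determinant one, with its invariant probability measure $\mathrm d\cL$. For $\cL\in\cX$ and $T\geqslant2$, we define
\[
 D_T^*(\Omega,\cL)=\sup_{T\leqslant t\leqslant2T}\ \sup_{x\in\R^2}|D(t\Omega+x,\cL)|.
\]
\end{definition}

\begin{theorem}\label{thm:rotation}
For every $\eps>0$ there is $C_\eps$ such that, for all convex sets $\Omega\subseteq B(0,1)$ and all $T\geqslant2$,
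\[
 \int_0^{2\pi}D_T^*(\Omega,\rho_\theta\Z^2)\dd\theta\leqslant C_\eps T^{25/39+\eps}.
\]
\end{theorem}

Note that $25/39=2/3-1/39$. The saving is larger for a generic lattice.

\begin{theorem}\label{thm:lattice}
Under the same hypotheses,
\[
 \int_{\cX}D_T^*(\Omega,\cL)\dd\cL\leqslant C_\eps T^{5/9+\eps}.
\]
\end{theorem}

Summing over dyadic $T$, we see that every bounded convex set satisfies \eqref{eq:problem} with any $\alpha>25/39$ for almost every rotation of $\Z^2$, and with any $\alpha>5/9$ for almost every lattice. In particular, Weyl's law on almost every flat two-dimensional torus holds with remainder $O(t^{5/9+\eps})$ at frequency $t$.

Both theorems depend on the following inequality. For a convex function $f$ and an interval $I$, we write
\[
 \omega(I)=|f'(I)|,\qquad d(I)=|I|\,\omega(I).
\]

\begin{theorem}\label{thm:dec}
Let $f\in C^2[0,1]$ satisfy $f(0)=0$, $0\leqslant f'\leqslant1$ and $f''>0$, and put
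\[
 \Psi(u)=(-f'(u),1)\otimes(u,f(u),1)\in\R^6.
\]
Let $0<\delta<1$, and let $\cJ$ be a family of nonoverlapping intervals $J\subseteq[0,1]$ with $|J|\,\omega(J)^2\geqslant\delta$. Suppose that each $F_J$ is a Schwartz function whose Fourier transform is supported in the $\delta$-neighborhood of $\Psi(J)$. Then, for every $\eps>0$,
\[
 \Big\|\sum_{J\in\cJ}F_J\Big\|_{L^{12}(\R^6)}
 \leqslant C_\eps\delta^{-\eps}\Big(\sum_{J\in\cJ}\|F_J\|_{L^{12}(\R^6)}^2\Big)^{1/2}.
\]
The constant $C_\eps$ does not depend on $f$.
\end{theorem}

For $f(u)=u^2/2$, this is the theorem of Bourgain, Demeter and Guth \cite{BDG16} for the cubic moment curve. The point is that no upper or lower bound for $f''$ enters. Uniform decoupling in $L^6$ for the planar curve itself was studied by Roy \cite{Roy25}.

A classical example limits the possible exponents in Theorems~\ref{thm:rotation} and~\ref{thm:lattice}.

\begin{example}[The disc]
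If $\Omega$ is the unit disc and $\cL\in\cX$, then $D_T^*(\Omega,\cL)\geqslant c_{\cL}T^{1/2}$ for all large $T$.
\end{example}

Indeed, the Fourier coefficient of $x\mapsto D(t\Omega+x,\cL)$ at a nonzero vector $\xi$ of the dual lattice has modulus $t|J_1(2\pi t|\xi|)|/|\xi|$. This suggests the following statement, which contains the Gauss circle conjecture and which we do not reach.

\begin{conjecture}
Theorems~\ref{thm:rotation} and~\ref{thm:lattice} hold with the exponent $1/2+\eps$.
\end{conjecture}

\subsection{Outline of the proof}

Poisson summation expresses the error as a sum over the dual lattice. Under a small affine deformation of the lattice, the terms of this sum oscillate with frequencies near the cone over $\Psi$. We prove Theorem~\ref{thm:dec} by the bilinear iteration of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ21}, which is modeled on Wooley's efficient congruencing \cite{Woo16}. That iteration uses cubic polynomials with prescribed critical points. Identity \eqref{eq:key} below supplies a substitute for any convex function.

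We apply Theorem~\ref{thm:dec} repeatedly along a tree of arcs, and stop when an arc is too flat for the given frequency or encloses too little area for the density of the lattice. The steps can be combined because the measure on the space of lattices is invariant. The twelfth moment is dominated by lattices with short vectors, so we divide by a weight which plays the role of the multiplicity in the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW20}. This gives Theorem~\ref{thm:lattice}.

For Theorem~\ref{thm:rotation}, we first cut the boundary into short arcs. After rescaling an arc, the rotated lattices form a long circle in $\cX$, which is well distributed by a count of integer matrices. The division into a moment estimate and a matrix count follows the two spacing problems of Bombieri and Iwaniec \cite{BI86,IM88}. Decoupling was brought into that method by Bourgain \cite{Bou17}.

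\section{Preliminaries}

We write $U\lesssim V$ for $U\leqslant CV$, and $U\lessapprox V$ if $U\leqslant C_\eps T^\eps V$ for each $\eps>0$. Constants never depend on $\Omega$ or on $f''$, and we may assume that $T$ is large. We put $e(y)=e^{2\pi iy}$ and denote the dual of $\Lambda$ by $\Lambda^*$. It is obtained by rotating $(\det\Lambda)^{-1}\Lambda$ through a right angle.

\subsection{Random lattices}

Siegel's formula \cite{Sie45} states that
\begin{equation}\label{eq:siegel}
 \int_{\cX}\sum_{z\in\cL\setminus\{0\}}F(z)\dd\cL=\int_{\R^2}F,\qquad F\geqslant0.
\end{equation}
Let $\cB_r=\{B\in\SL_2(\R):\|B-1\|\leqslant r\}$. For a measure $\nu$ on $\cX$, let $\nu_r$ be the average of its translates by $B\in\cB_r$ with respect to Haar measure.

\begin{definition}
A measure $\nu$ on $\cX$ of mass at most one is regular if
\begin{equation}\label{eq:regular}
 \int\sum_{z\in\cL\setminus\{0\}}F(z)\dd\nu(\cL)\lesssim\int_{\R^2}F
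\end{equation}
for every $F\geqslant0$ which is nonincreasing along rays from the origin. It is $r$-spread if $\nu_r$ has a density whose norm in $L^2(\cX)$ is $O(1)$.
\end{definition}

If $\nu$ is regular, then \eqref{eq:regular} also holds with $\cL^*$ in place of $\cL$.

\begin{lemma}\label{lem:circle}
Let $g\in\SL_2(\R)$, and let $\nu$ be the distribution of $g\rho_\theta\Z^2$ for uniform $\theta$. Then $\nu$ is regular, uniformly in $g$. If $r$ is sufficiently small and $\|g\|\gtrsim1/r$, then $\nu$ is $r$-spread.
\end{lemma}

\begin{proof}
For \eqref{eq:regular}, we may assume that $g=1$ and that $F$ is the indicator of a star-shaped set with radial function $R(\theta)$. The left side is at most the average of $\#\{z\in\Z^2:0<|z|\leqslant R(\theta)\}\leqslant8R(\theta)^2$, as required.

For the second assertion, the singular value decomposition allows us to take $g=\operatorname{diag}(s^{-1},s)$ with $s=\|g\|$. The density of $\nu_r$ at $\cL'$ is comparable to $r^{-3}\int\#\{B\in\cB_r:B\cL=\cL'\}\dd\nu(\cL)$. Integrating this against $\nu_r$, we see that it suffices to prove
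\begin{equation}\label{eq:spacing}
 \sum_{M\in\SL_2(\Z)}
 \big|\{(\theta,\theta'):g\rho_{\theta'}M\rho_{-\theta}g^{-1}\in\cB_{3r}\}\big|\lesssim r^3.
\end{equation}
With $v=\rho_{-\theta}(1,0)$, the condition in \eqref{eq:spacing} implies
\[
 \|M\|\lesssim s^2r,\qquad \rho_{\theta'}Mv=\big(1+O(r),\,O(r/s^2)\big).
\]
For given $M$ and $\theta$, this confines $\theta'$ to a set of measure $O(r/s^2)$.

Unless $M$ is one of the four rotations, its norm $n$ satisfies $n^2+n^{-2}\geqslant3$. We have $|Mv|^2=n^{-2}+(n^2-n^{-2})\sin^2(\theta-\theta_M)$ for some $\theta_M$. Hence $\sin^2(\theta-\theta_M)=(1+O(r))/(n^2+1)$, which confines $\theta$ to a set of measure $O(r/n)$. There are $O(n^2)$ matrices in $\SL_2(\Z)$ of norm at most $n$. The left side of \eqref{eq:spacing} is therefore $\lesssim rs^{-2}(1+s^2r^2)\lesssim r^3$.
\end{proof}

We also need two deterministic counts. Consider the parallelogram
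\[
 P=P(\ell,h,s)=\{z:|z_1|\leqslant\ell,\ |z_2-sz_1|\leqslant h\}.
\]
Let $\|\cdot\|_P$ be the norm with unit ball $P$, and put $y_P(\Lambda)=\max_{z\in\Lambda\setminus\{0\}}\|z\|_P^{-1}$. Minkowski's second theorem gives the standard bound
\begin{equation}\label{eq:count}
 \#\{z\in\Lambda\setminus\{0\}:\|z\|_P\leqslant k\}\lesssim k\,y_P(\Lambda)+k^2|P|/\det\Lambda,\qquad k>0.
\end{equation}
Taking $k$ comparable to $\det\Lambda/(\ell h)$ and rotating through a right angle, we get
\begin{equation}\label{eq:dualcount}
 \#\{\xi\in\Lambda^*\setminus\{0\}:|\xi_2|\lesssim h^{-1},\ |\xi_1+s\xi_2|\lesssim\ell^{-1}\}
 \lesssim\frac{\det\Lambda}{\ell h}\,(1+y_P(\Lambda)).
\end{equation}

\subsection{Some reductions}

\begin{definition}\label{def:arc}
Let $1\leqslant\lambda\leqslant T^2$. An arc function with parameters $(T,\lambda)$ is a function
\[
 \phi(\xi)=\frac{T^2}{\lambda}\,a(\xi)\int_{I_0}\psi(u)\,e(\xi\cdot p(u))\dd u,\qquad p(u)=(u,f(u)).
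\]
Here $f$ is smooth, $f''>0$, and $|u|+|f|+|f'|+|\psi|+|\psi'|\lesssim1$ on the compact interval $I_0$. The function $a$ is supported where $\xi_2\sim\lambda$ and $|\xi_1|\lesssim\lambda$, and $|\partial^\alpha a|\lesssim_\alpha\lambda^{-|\alpha|}$.
\end{definition}

For any bounded, compactly supported $\phi$, we write
\[
 S\phi(\Lambda,x)=\sum_{\xi\in\Lambda^*\setminus\{0\}}\phi(\xi)e(\xi\cdot x),\qquad
 S^*\phi(\cL)=\sup_{T\leqslant t\leqslant2T}\sup_x|S\phi(t^{-1}\cL,x)|.
\]
For an interval $J\subseteq I_0$, let $\phi_J$ be the function obtained by integrating over $J$ in Definition~\ref{def:arc}, and let $s_J$ be the value of $f'$ at the left endpoint of $J$. Put $s_\xi=-\xi_1/\xi_2$, so that $\xi\cdot p'(u)=\xi_2(f'(u)-s_\xi)$. For $\ell,|s|\lesssim1$, define
\[
 M_{\ell,s}(\xi)=\frac{T^2}{\lambda}\min\Big\{\ell,\frac1{\lambda|s_\xi-s|}\Big\}
\]
on the triangle $0<\xi_2\lesssim\lambda$, $|s_\xi|\lesssim1$, and let $M_{\ell,s}=0$ elsewhere. We use the first derivative test when $|s_\xi-s_J|\geqslant2\omega(J)$ and the trivial bound otherwise to obtain
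\begin{equation}\label{eq:major}
 |\phi_J|\lesssim(1+\lambda d(J))\,M_{|J|,s_J}.
\end{equation}

\begin{lemma}\label{lem:M}
We have $\|M_{\ell,s}\|_2^2\lesssim T^4\ell/\lambda$. If $\nu$ is regular, then $\int S^*M_{\ell,s}\dd\nu\lesssim\log T$. If $\det\Lambda\sim T^{-2}$, then
\begin{equation}\label{eq:Mpoint}
 \sum_{\xi\in\Lambda^*}M_{\ell,s}(\xi)\lesssim\big(1+y_{P(\ell,1/\lambda,s)}(\Lambda)\big)\log T.
\end{equation}
\end{lemma}

\begin{proof}
Integration in the variables $(\xi_2,s_\xi)$ gives the first bound and $\|M_{\ell,s}\|_1\lesssim T^2\log T$. Since $M_{\ell,s}$ is nonincreasing along rays, the supremum defining $S^*M_{\ell,s}$ is attained at $t=T$, $x=0$, and \eqref{eq:regular} applies.

On its support, $M_{\ell,s}$ is dominated by the sum over $0\leqslant j\lesssim\log T$ of $2^{1-j}T^2\ell/\lambda$ times the indicator of $\{|\xi_1+s\xi_2|\lesssim2^j/\ell\}$. Apply \eqref{eq:dualcount} to each $P(2^{-j}\ell,1/\lambda,s)$. This proves \eqref{eq:Mpoint}, because $y_P$ increases with $P$.
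\end{proof}

\begin{lemma}\label{lem:reduction}
Let $0<\alpha<2/3$, and let $\nu$ be regular and rotation invariant. Suppose that $\int S^*\phi\dd\nu\lessapprox T^\alpha$ for all arc functions with $T^{2\alpha}\leqslant\lambda\leqslant T^{2-\alpha}$. Then $\int D_T^*(\Omega,\cL)\dd\nu\lessapprox T^\alpha$ for all convex $\Omega\subseteq B(0,1)$.
\end{lemma}

\begin{proof}
We can cut $I_0$ into $O(\lambda^{1/2})$ intervals with $|J|,\omega(J)\leqslant\lambda^{-1/2}$. By \eqref{eq:major} and Lemma~\ref{lem:M}, we get $\int S^*\phi\dd\nu\lessapprox\lambda^{1/2}$. Thus the hypothesis holds for $1\leqslant\lambda\leqslant T^{2-\alpha}$.

Let $h=T^{\alpha-2+\eps}$. Approximating the inner and outer parallel bodies of $\Omega$, choose smooth convex bodies $\Omega^\pm$ of positive curvature such that
\[
 \Omega^-+B(0,h)\subseteq\Omega,\qquad\Omega+B(0,h)\subseteq\Omega^+,\qquad|\Omega^+\setminus\Omega^-|\lesssim h.
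\]
We allow $\Omega^-=\varnothing$. Let $\varphi$ be a smooth even probability density supported in $B(0,1)$. The convolutions of $\mathbf 1_{\Omega^\pm}$ with $h^{-2}\varphi(\cdot/h)$ bound $\mathbf 1_\Omega$ from above and below. Poisson summation gives
\[
 D_T^*(\Omega,\cL)\lesssim T^2h+\sum_\pm S^*\phi^\pm(\cL),\qquad
 \phi^\pm(\xi)=T^2\widehat\varphi(h\xi)\int_{\Omega^\pm}e(\xi\cdot z)\dd z.
\]
By \eqref{eq:regular}, the frequencies $|\xi|\lesssim1$ and $|\xi|\gtrsim T^{2-\alpha}$ contribute $O(1)$ to the integral. Split the others smoothly into four sectors and into dyadic pieces. After a rotation, each piece is supported where $\lambda/2\leqslant\xi_2\leqslant2\lambda$ and $|s_\xi|\leqslant2$.

Integrating in $z_2$ produces $(2\pi i\xi_2)^{-1}$ times integrals over the lower and upper boundaries of $\Omega^\pm$. Complex conjugation replaces $p$ by $-p$, so it is enough to consider the graph of a convex function $f$. The part where $|f'|>3$ gives a function of size $O(M_{1,0})$ by the first derivative test, and is covered by Lemma~\ref{lem:M}. The part where $|f'|\leqslant3$ gives an arc function.
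\end{proof}

Both main theorems will follow from the next estimate.

\begin{proposition}\label{prop:main}
Let $\phi$ be an arc function with $T\leqslant\lambda\leqslant T^2$. Let $\nu$ be regular, $\lambda^{-1}$-spread, and supported on lattices whose nonzero vectors have length $\gtrsim T^{-2}$. Then
\begin{equation}\label{eq:main}
 \int S^*\phi\dd\nu\lessapprox\lambda^{1/6}\big(T^2/\lambda+T^{2/3}\big)^{5/12}.
\end{equation}
\end{proposition}

\section{Decoupling for convex curves}

In this section, $f$ and $\Psi$ are as in Theorem~\ref{thm:dec}.

\subsection{A substitute for cubic polynomials}

For $a,b\in[0,1]$, let $u\mapsto mu+n$ be the line meeting the graph of $f$ above $a$ and $b$, or the tangent line if $a=b$. Define
\begin{align*}
 h_{a,b}(u)&=f(u)-mu-n,\\
 \Phi_{a,b}(u)&=h_{a,b}(u)f'(u)+\big(m-f'(a)-f'(b)\big)f(u)+f'(a)f'(b)u.
\end{align*}
The function $\Phi_{a,b}$ is a combination of $ff'$, $uf'$, $f'$, $f$ and $u$ with coefficients of modulus at most one. Thus $\Phi_{a,b}=v_{a,b}\cdot\Psi$ for a vector with $|v_{a,b}|\leqslant3$. Differentiating, we find
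\begin{equation}\label{eq:key}
 \Phi_{a,b}'(u)=h_{a,b}(u)f''(u)+\big(f'(u)-f'(a)\big)\big(f'(u)-f'(b)\big).
\end{equation}
By convexity, both terms have the sign of $(u-a)(u-b)$. They cannot cancel, whatever the size of $f''$. Comparing the slopes of chords also gives
\begin{equation}\label{eq:chord}
 h_{a,b}(u)=\frac{u-b}{b-a}\,h_{b,u}(a),\qquad a\neq b.
\end{equation}

We prove Theorem~\ref{thm:dec} together with a weighted inequality of lower degree. For $r\in\{2,3\}$, put $q=r(r+1)$ and $\sigma(I)=|I|\omega(I)^{r-1}$.

\begin{definition}\label{def:config}
Let $R\geqslant1$ and $A\geqslant3$. A configuration of degree $r$ consists of a function $f$ as above, a number $\delta>0$, an interval $I_0$ with $\sigma(I_0)\leqslant R\delta$, a family $\cJ$ of nonoverlapping subintervals with $\sigma(J)\geqslant\delta$, Schwartz functions $F_J$ on $\R^6$, and a function $G$, subject to the following conditions.
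\begin{enumerate}
\item If $r=3$, then $A=3$, $G=1$, and $\widehat F_J$ is supported in the $\delta$-neighborhood of $\Psi(J)$.
\item If $r=2$, then $G$ is a Schwartz function, and for each $b\in I_0$ there are $v_b\in\R^6$ and $\Phi_b\in C^1(I_0)$ with
\begin{equation}\label{eq:degree2}
 \Phi_b'(u)=c_1(u)(u-b)f''(u)+c_2(u)\big(f'(u)-f'(b)\big),\qquad1\leqslant c_1,c_2\leqslant A.
\end{equation}
The functions $c_1,c_2$ may depend on $b$. Moreover, $v_b\cdot\supp\widehat G$ has diameter at most $A\delta$, and
\begin{equation}\label{eq:support}
 v_b\cdot\supp\widehat F_J\subseteq\Phi_b(J)+[-A\delta,A\delta],\qquad J\in\cJ.
\end{equation}
\end{enumerate}
\end{definition}

When $r=3$, we set $v_b=v_{b,b}$ and $\Phi_b=\Phi_{b,b}$, so that \eqref{eq:support} holds in this case too. Write $\mathrm d\mu=|G|^2\dd x$ and
\[
 F_I=\sum_{J\in\cJ,\,J\subseteq I}F_J,\qquad
 [I]=\Big(\sum_{J\in\cJ,\,J\subseteq I}\|F_J\|_{L^q(\mu)}^2\Big)^{1/2}.
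\]
Let $\fD_r(R,A)$ be the least constant such that $\|F_{I_0}\|_{L^q(\mu)}\leqslant\fD_r(R,A)[I_0]$ for every configuration. The restriction of a configuration to a subinterval is again a configuration.

\subsection{The iteration}

The next proposition, with $r=3$, $I_0=[0,1]$ and $R=1/\delta$, gives Theorem~\ref{thm:dec}.

\begin{proposition}\label{prop:dec}
For $r=2,3$ and every $\eps>0$, we have $\fD_r(R,A)\leqslant C_\eps A^{C_\eps}R^\eps$.
\end{proposition}

\begin{proof}
We treat $r=2$ first and use that case when $r=3$. Given a configuration, put $U=|I_0|$, $V=\omega(I_0)$ and $\tau(I)=|I|/U+\omega(I)/V$. Then $\tau$ is a measure of mass two on $I_0$, and
\begin{equation}\label{eq:tau}
 \sigma(I)/\sigma(I_0)\leqslant\tau(I)^r.
\end{equation}
Hence $\#\cJ\leqslant2R^{1/r}$ and $\fD_r(R,A)\lesssim R^{1/4}$.

Let $\eta$ be the infimum of the exponents $\eta'$ for which
\begin{equation}\label{eq:hyp}
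 \fD_r(R,A)\leqslant C'A^{C'}R^{\eta'}\quad\text{for all }R,A
\end{equation}
holds with some $C'$, and suppose that $\eta>0$. Fix an integer $k\geqslant12/\eta$ and put $\beta=\eta r^{-k}$. We shall choose $0<\kappa\leqslant\beta$ in terms of $\beta$, and then $\eta'>\eta$ close to $\eta$. Implicit constants may depend on these numbers. We may assume $R\geqslant2$. Let $\gamma=R^{-\kappa}$.

\textbf{Step 1.} Partitions. To cut $I_0$ at size $y$ means to remove consecutive intervals with $\sigma(I)=y\sigma(I_0)$, starting from the left, until the remaining interval has at most this size. By \eqref{eq:tau}, consecutive cut points are at $\tau$-distance at least $y^{1/r}$.

Cut $I_0$ at size $\gamma$ and call the pieces blocks. Every block $K$ except the last has $|K|\geqslant\gamma U$ and $\omega(K)\geqslant\gamma V$. Two intervals are called separated if they lie in blocks which have at least two other blocks between them. If $a$ and $u$ belong to separated intervals, then
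\begin{equation}\label{eq:transversal}
 |u-a|\geqslant\gamma U,\qquad|f'(u)-f'(a)|\geqslant\gamma V,\qquad h_{a,a}(u)\geqslant\gamma^2UV.
\end{equation}
For the last bound, use the change of slope on the intermediate block nearer to $a$ and the length of the one nearer to $u$.

Next, cut $I_0$ at each of the sizes $R^{-r^i\beta}$, $0\leqslant i\leqslant k$. Let $\cP_j$ be the partition generated by the endpoints of the blocks and the cut points with $i\leqslant j$. There are $O(R^{\eta/2})$ cut points in total. By Cauchy--Schwarz, the members of $\cJ$ containing one in their interior contribute $O(R^{\eta/4})[I_0]$, and we remove them.

Call an interval occupied if it contains a member of $\cJ$. An occupied interval satisfies $R^{-1}\leqslant d(I)/d(I_0)\leqslant1$. After splitting $\cJ$ into $O((\log R)^{k+1})$ families, we may assume that
\begin{equation}\label{eq:uniform}
 d(I)\leqslant2d(I')\quad\text{for all occupied }I,I'\in\cP_j,\quad0\leqslant j\leqslant k.
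\end{equation}
Only occupied intervals will be considered below.

Let $B_j$ be the least constant such that
\[
 \int|F_I|^2|F_{I'}|^{q-2}\dd\mu\leqslant B_j[I]^2[I']^{q-2}
\]
for all separated $I,I'\in\cP_j$. At each point, choose a block $K$ for which $|F_K|$ is largest. At most five blocks are not separated from it. Since $\#\cP_0\lesssim R^{\beta/2}$, we get
\[
 |F_{I_0}|\lesssim\max_K|F_K|+R^\beta\max_{I,I'}|F_I|^{2/q}|F_{I'}|^{1-2/q},
\]
where $I,I'\in\cP_0$ are separated. Therefore
\begin{equation}\label{eq:broad}
 \|F_{I_0}\|_{L^q(\mu)}\lesssim\big(\fD_r(R^{1-\kappa},A)+R^{2\beta}B_0^{1/q}\big)[I_0].
\end{equation}

\textbf{Step 2.} Orthogonality. Let $j<k$, and let $I\in\cP_j$ and $I'\in\cP_j\cup\cP_{j+1}$ be separated. We claim that
\begin{equation}\label{eq:orth}
 \int|F_I|^2|F_{I'}|^{q-2}\dd\mu\lesssim A\gamma^{-2}
 \sum_{H\in\cP_{j+1},\,H\subseteq I}\int|F_H|^2|F_{I'}|^{q-2}\dd\mu.
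\end{equation}
Fix $b\in I'$. By \eqref{eq:key} or \eqref{eq:degree2}, the oscillation of $\Phi_b$ on $I'$ is at most $2A\sigma(I')$. The same formulas and \eqref{eq:transversal} show that $\Phi_b$ is monotone on $I$, with
\[
 |\Phi_b'|\geqslant\gamma^2\sigma(I_0)\,(1/U+f''/V).
\]
We have $\delta\leqslant\sigma(I')\leqslant R^{-r^j\beta}\sigma(I_0)$. By \eqref{eq:support}, the map $\xi\mapsto v_b\cdot\xi$ sends the Fourier support of $F_HF_{I'}^{(q-2)/2}G$ into the $O(AR^{-r^j\beta}\sigma(I_0))$-neighborhood of $\Phi_b(H)+c$, where $c$ is independent of $H$.

The intervals $H$ for which this neighborhood contains a given number all meet an interval of $\tau$-measure $O(A\gamma^{-2}R^{-r^j\beta})$. For each $i\leqslant j+1$, the cut points with index $i$ are at $\tau$-distance at least $R^{-r^j\beta}$ from one another. Thus the Fourier supports have overlap $O(A\gamma^{-2})$, and Plancherel's theorem proves \eqref{eq:orth}.

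\textbf{Step 3.} Refining the other interval. Let $H\in\cP_{j+1}$ and $I'\in\cP_j$ be separated. We claim that
\begin{equation}\label{eq:other}
 \int|F_H|^{2r}|F_{I'}|^{q-2r}\dd\mu\lesssim A\gamma^{-C}R^\beta B_{j+1}[H]^{2r}[I']^{q-2r},
\end{equation}
where $C$ depends only on $\beta$. For $r=2$, this follows from \eqref{eq:orth} applied to the pair $(I',H)$.

Let $r=3$ and fix $a\in H$. For $b,u\in I'$, formulas \eqref{eq:key} and \eqref{eq:chord} give
\[
 \Phi_{a,b}'(u)=\frac{h_{b,u}(a)}{b-a}\,(u-b)f''(u)+\big(f'(u)-f'(a)\big)\big(f'(u)-f'(b)\big).
\]
If $z$ is whichever of $b,u$ is nearer to $a$, then $h_{z,z}(a)\leqslant h_{b,u}(a)\leqslant|b-a|V$ by convexity. By \eqref{eq:transversal}, the two coefficients $h_{b,u}(a)/(b-a)$ and $f'(u)-f'(a)$ have modulus in $[\gamma^2V,V]$. Both have the sign of $b-a$.

For $u\in H$, we have $|h_{a,b}(u)|\leqslant V|H|$. Hence \eqref{eq:key} bounds the oscillation of $\Phi_{a,b}$ on $H$ by $2Vd(H)$. Also $\delta\leqslant Vd(H)$, since $H$ is occupied.

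These facts and \eqref{eq:uniform} show that the functions $F_{H'}$, for $H'\in\cP_{j+1}$ contained in $I'$, form a configuration of degree two on $I'$. Its weight is $G=F_H^3$, its vectors are $\pm v_{a,b}/(\gamma^2V)$, and its parameters $(\delta,R,A)$ are $(d(H)/2,\,2R,\,48\gamma^{-2})$. The case $r=2$ with $\eps=\beta/6$ yields
\[
 \int|F_H|^6|F_{I'}|^6\lesssim\gamma^{-C}R^\beta
 \Big(\sum_{H'}\Big(\int|F_H|^6|F_{H'}|^6\Big)^{1/3}\Big)^3.
\]
By Cauchy--Schwarz, $\int|F_H|^6|F_{H'}|^6\leqslant B_{j+1}[H]^6[H']^6$. This proves \eqref{eq:other}.

\textbf{Step 4.} Improving the exponent. H\"older's inequality gives
\[
 \int|F_H|^2|F_{I'}|^{q-2}\dd\mu\leqslant
 \Big(\int|F_H|^{2r}|F_{I'}|^{q-2r}\dd\mu\Big)^{1/r}\Big(\int|F_{I'}|^q\dd\mu\Big)^{1-1/r}.
\]
Together with \eqref{eq:orth} and \eqref{eq:other}, this implies, after increasing $C$,
\[
 B_j\lesssim A^2\gamma^{-C}R^\beta\,B_{j+1}^{1/r}\,\fD_r(R^{1-r^j\beta},A)^{q(1-1/r)}.
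\]
Iterate from $j=0$ to $k-1$, and use $B_k\leqslant\fD_r(R,A)^q$ and \eqref{eq:hyp}. We obtain
\[
 B_0^{1/q}\lesssim A^{C'+1}\gamma^{-C}R^\beta R^{\eta'(1-k\beta(1-1/r))}
 \leqslant A^{C'+1}R^{\eta'+C\kappa-5\beta}.
\]
Choose $\kappa$ so that $C\kappa\leqslant\beta$. Returning to \eqref{eq:broad} and including the losses from Step~1, we find
\[
 \fD_r(R,A)\lesssim A^{C'+1}(\log R)^{k+1}\big(R^{\eta/4}+R^{\eta'(1-\kappa)}+R^{\eta'-2\beta}\big).
\]
When $\eta'$ is close enough to $\eta$, all three exponents are less than $\eta$. This contradiction proves the proposition.
\end{proof}

\section{A weighted moment estimate}

Fix an arc function with $T\leqslant\lambda\leqslant T^2$ and a small $\eps>0$, and put $L=T^\eps$. In this section implicit constants may depend on $\eps$, while the constants $C$ in exponents of $L$ are absolute.

Writing $\Lambda=s\cL$, we give the space of all lattices the measure $\mathrm d\Lambda=s^{-1}\dd s\dd\cL$. It is invariant under all linear maps of positive determinant. For fixed $m\geqslant4$, let $X_m$ be the set of lattices with $m^{-1}\leqslant T^2\det\Lambda\leqslant m$ whose nonzero vectors have length at least $T^{-m}$. Implicit constants may also depend on $m$. We write $\|\phi\|_\Lambda$ for the $L^{12}$ norm of $S\phi(\Lambda,\cdot)$ with respect to the probability measure on $\R^2/\Lambda$.

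\subsection{Stopping intervals}

We construct a tree of intervals with root $I_0$. An interval $I$ is active if
\begin{equation}\label{eq:active}
 d(I)>L^7/\lambda\quad\text{and}\quad|I|d(I)>T^{-2}.
\end{equation}
Otherwise it is a stopping interval. We divide an active interval into consecutive children $J$ with $d(J)=d(I)/L$, except that the last child may have a smaller value of $d$. By Cauchy--Schwarz there are at most $L^{1/2}+1$ children. The tree has $O(1/\eps)$ generations, with an absolute constant.

Let $\ell_J$ be the length of the parent of $J$, with $\ell_{I_0}=1+|I_0|$, and put
\[
 P_J=P(\ell_J,L^7/\lambda,s_J).
\]
If $J$ is a stopping interval with $d(J)>L^7/\lambda$, put $P_J'=P(|J|,d(J),s_J)$. In all other cases put $P_J'=P_J$. Define
\[
 w_J=1+y_{P_J}^2+y_{P_J'}^2,\qquad W_I=\sum_{J\subseteq I}w_J,\qquad W=W_{I_0},
\]
where the sum runs over $I$ and all its descendants.

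For an active $I$, let
\[
 g_Iz=\Big(\frac{z_1}{|I|},\frac{z_2-s_Iz_1}{d(I)}\Big),\qquad r_I=\frac{L^4}{\lambda d(I)}<L^{-3}.
\]
For a $2\times2$ matrix $Y$, we write $B_Y=g_I^{-1}(1+Y)g_I$.

\begin{lemma}\label{lem:weights}
The weights have the following properties.
\begin{enumerate}
\item If $J$ is a child of $I$ and $\|Y\|\leqslant r_I$, then $W_J(B_Y^{-1}\Lambda)\sim W_J(\Lambda)$.
\item If $B\in\cB_{1/\lambda}$ and $T\leqslant t\leqslant2T$, then $W(t^{-1}B\cL)\sim W(T^{-1}\cL)$.
\item If $\nu$ is as in Proposition~\ref{prop:main}, then
\[
 \int W(T^{-1}\cL)\dd\nu\lesssim L^C\big(T^2/\lambda+T^{2/3}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a parallelogram occurring in $W_J$. Since $d(H)/d(I)\leqslant|H|/|I|$ for $H\subseteq I$, its image under $g_I$ has the form $P(\ell,h,s)$ with $0\leqslant s\leqslant1$ and $L^3r_I\leqslant h\leqslant\ell\leqslant1$. It therefore lies between the discs of radii $L^3r_I/2$ and $3$ about the origin. Hence $B_Y$ changes $\|\cdot\|_P$ by a factor of at most two, which proves (1). Similarly, every parallelogram in $W$ lies between discs of radii $\gtrsim L^7/\lambda$ and $O(1)$, which proves (2).

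By \eqref{eq:regular}, the set where $y_P(T^{-1}\cL)>y$ has $\nu$-measure $O(T^2|P|/y^2)$. Also $y_P(T^{-1}\cL)\lesssim T^3$ on the support of $\nu$. Thus
\[
 \int w_J(T^{-1}\cL)\dd\nu\lesssim1+T^2(|P_J|+|P_J'|)\log T\lesssim(1+L^7T^2\ell_J/\lambda)\log T.
\]
Here we used that $|P_J'|\lesssim T^{-2}$ whenever $P_J'\neq P_J$. In each generation, $\sum(|I|^2\omega(I))^{1/3}\lesssim1$ by H\"older's inequality, so there are $O(T^{2/3})$ active intervals. The tree thus has $O(LT^{2/3})$ members, and $\sum_J\ell_J\lesssim L$. This proves (3).
\end{proof}

\subsection{Decoupling along the tree}

The weight $W$ does not depend on the amplitudes $a$ and $\psi$ of the arc function.

\begin{proposition}\label{prop:moment}
For every fixed $m$, we have
\[
 \int_{X_m}\|\phi\|_\Lambda^{12}\,W(\Lambda)^{-5}\dd\Lambda\lesssim L^C\,T^2/\lambda.
\]
\end{proposition}

\begin{proof}
Split $a$ smoothly into $O(L^3)$ pieces. At the cost of a factor $L^C$, we may assume that for some $\lambda_*\sim\lambda$,
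\begin{equation}\label{eq:shell}
 \supp a\subseteq\{|\xi_2-\lambda_*|\leqslant L^{-3}\lambda\},\qquad|\partial^\alpha a|\lesssim_\alpha(L^3/\lambda)^{|\alpha|}.
\end{equation}
This replaces the cone over $\Psi$ by the curve itself, in the spirit of \cite{PS07}. Put
\[
 E_m(I)=\int_{X_m}\|\phi_I\|_\Lambda^{12}\,W_I^{-5}\dd\Lambda.
\]
We shall use the following consequence of Parseval's identity and \eqref{eq:siegel}. If a function $\varphi$ satisfies $\sup_x|S\varphi(\Lambda,x)|\lesssim L^Cw_J(\Lambda)^{1/2}$ on $X_m$, then
\begin{equation}\label{eq:parseval}
 \int_{X_m}\|\varphi\|_\Lambda^{12}\,w_J^{-5}\dd\Lambda
 \lesssim L^C\int_{X_m}\sum_{\xi\in\Lambda^*\setminus\{0\}}|\varphi(\xi)|^2\dd\Lambda
 \lesssim L^CT^{-2}\|\varphi\|_2^2.
\end{equation}

\textbf{Step 1.} Stopping intervals. We claim that every stopping interval satisfies
\begin{equation}\label{eq:stop}
 E_m(J)\lesssim L^CT^2|J|/\lambda.
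\end{equation}
If $d(J)\leqslant L^7/\lambda$, this follows from \eqref{eq:major}, Lemma~\ref{lem:M} and \eqref{eq:parseval}.

Suppose that $d(J)>L^7/\lambda$, so that $|P_J'|\lesssim T^{-2}$. By \eqref{eq:shell}, we have $|\check a(z)|\lesssim L^C\lambda^2(1+\lambda|z|)^{-10}$. Hence the inverse Fourier transform
\[
 \check\phi_J(z)=\frac{T^2}\lambda\int_J\psi(u)\,\check a(z+p(u))\dd u
\]
satisfies
\[
 |\check\phi_J(z)|\lesssim L^CT^2\big(1+\lambda\dist(-z,p(J))\big)^{-8},\qquad
 \|\check\phi_J\|_1\lesssim L^CT^2|J|/\lambda.
\]
In particular, $\|\phi_J\|_2^2\lesssim L^CT^4|J|/\lambda$. The $2^j/\lambda$-neighborhood of $p(J)$ lies in a translate of $C2^jP_J'$. By \eqref{eq:count}, any such translate contains $O(4^jw_J^{1/2})$ points of $\Lambda$. Poisson summation now gives
\[
 |S\phi_J(\Lambda,x)|=\det\Lambda\,\Big|\sum_{z\in\Lambda}\check\phi_J(x+z)\Big|\lesssim L^Cw_J^{1/2},
\]
and \eqref{eq:parseval} proves \eqref{eq:stop}.

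\textbf{Step 2.} The nonstationary part. Let $I$ be active. From now on, $J$ ranges over its children. Fix a smooth function $\chi$ equal to one on $[-1,1]$ and supported in $[-2,2]$. Write $\phi_J=\phi_J^0+\phi_J^1$, where $\phi_J^0$ is obtained by inserting the factor
\[
 \chi\big(L^3(s_\xi-f'(u))/\omega(I)\big)
\]
in the integral defining $\phi_J$. This factor has bounded variation in $u$, since $f'$ is monotone. Wherever it differs from one, we have $|s_\xi-f'(u)|\gtrsim L^{-3}(\omega(I)+|s_\xi-s_J|)$. The first derivative test and the bound $1/(\lambda\omega(I))\leqslant|I|$ give $|\phi_J^1|\lesssim L^3M_{|I|,s_J}$. By Lemma~\ref{lem:M} and \eqref{eq:parseval},
\begin{equation}\label{eq:far}
 \int_{X_m}\|\phi_J^1\|_\Lambda^{12}\,w_J^{-5}\dd\Lambda\lesssim L^CT^2|I|/\lambda.
\end{equation}

\textbf{Step 3.} Decoupling near a fixed lattice. Let $\chi_0\geqslant0$ be a nonzero smooth function supported in the unit ball of $2\times2$ matrices. Let $\pi$ be the probability measure proportional to $\chi_0(Y/r_I)^{12}\dd Y$. We claim that for each $\Lambda\in X_m$,
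\begin{equation}\label{eq:local}
 \int\Big\|\sum_J\phi_J^0\Big\|_{B_Y^{-1}\Lambda}^{12}\dd\pi
 \lesssim L^\eps\Big(\sum_J\Big(\int\|\phi_J^0\|_{B_Y^{-1}\Lambda}^{12}\dd\pi\Big)^{1/6}\Big)^6+T^{-10}.
\end{equation}

Let $p_I$ be the left endpoint of $p(I)$ and put $\tilde p(u)=g_I(p(u)-p_I)$. Then $\tilde p(u)=(\tilde u,\tilde f(\tilde u))$, where $\tilde u$ runs over $[0,1]$ and $\tilde f$ satisfies the hypotheses of Theorem~\ref{thm:dec}. Denote its associated curve by $\tilde\Psi$. The dual of $B_Y^{-1}\Lambda$ consists of the vectors $B_Y^{\mathsf T}\xi$ with $\xi\in\Lambda^*$. If $\zeta=g_I^{-\mathsf T}\xi$ and $z=(1+Y)g_I(p_I+x)$, then
\[
 B_Y^{\mathsf T}\xi\cdot(p(u)+x)=\zeta\cdot\tilde p(u)+\zeta\cdot(Y\tilde p(u)+z).
\]
Consequently,
\begin{equation}\label{eq:planewaves}
 \chi_0(Y/r_I)\,S\phi_J^0(B_Y^{-1}\Lambda,x)
 =\sum_\zeta\int_Jb_{\zeta,u}(Y)\,e\big(\zeta\cdot(Y\tilde p(u)+z)\big)\dd u,
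\end{equation}
where, with $\zeta'=(1+Y)^{\mathsf T}\zeta$,
\[
 b_{\zeta,u}(Y)=\frac{T^2}\lambda\,\chi_0(Y/r_I)\,a(g_I^{\mathsf T}\zeta')\,
 \chi\big(L^3(s_{\zeta'}-\tilde f'(\tilde u))\big)\,\psi(u)\,e(\zeta\cdot\tilde p(u)).
\]
Averaging in $x$ is the same as averaging in $z$ over the fixed torus $\R^2/g_I\Lambda$.

By \eqref{eq:shell} and $r_I<L^{-3}$, the function $b_{\zeta,u}$ vanishes unless
\[
 \zeta=\lambda_*d(I)\big((-\tilde f'(\tilde u),1)+O(L^{-3})\big).
\]
Since $\|g_I\|\lesssim1/d(I)$, we also have $|\partial_Y^\alpha b_{\zeta,u}|\lesssim_\alpha T^2r_I^{-|\alpha|}$. Truncate the Fourier transform of $b_{\zeta,u}$ smoothly to the ball of radius $L/r_I=L^{-3}\lambda d(I)$. The error in $L^{12}(\mathrm dY)$ is $O_n(L^{-n}T^2r_I^{1/3})$ for every $n$. Since $\Lambda\in X_m$, only $T^{O_m(1)}$ vectors $\zeta$ occur. For large $n$, all these errors are covered by the last term in \eqref{eq:local}.

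After this truncation, the right side of \eqref{eq:planewaves}, as a function of $(Y,z)\in\R^6$, has its Fourier support within $O(L^{-3}\lambda d(I))$ of $\lambda_*d(I)\tilde\Psi(\tilde J)$. Here $\tilde J$ is the image of $J$ in $[0,1]$. For every child except the last, $|\tilde J|\,|\tilde f'(\tilde J)|=L^{-1}$, and therefore $|\tilde J|\,|\tilde f'(\tilde J)|^2\geqslant L^{-2}$.

Multiply by $\chi_1(z/Z)$, where $\chi_1$ is a nonzero Schwartz function with compact Fourier support. After a dilation, Theorem~\ref{thm:dec} applies with $\delta=L^{-2}$. We treat the last child by the triangle inequality and let $Z\to\infty$. This proves \eqref{eq:local}.

\textbf{Step 4.} Averaging over lattices. Put $W^0=\sum_JW_J\leqslant W_I$. For $x_J\geqslant0$, H\"older's inequality gives
\[
 \Big(\sum_Jx_J^{1/6}\Big)^6\leqslant(W^0)^5\sum_Jx_JW_J^{-5}.
\]
Use this in \eqref{eq:local}, with the weights evaluated at $\Lambda$. By Lemma~\ref{lem:weights}(1), we may move them inside the integrals, and we obtain
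\[
 \int\frac{\|\sum_J\phi_J^0\|_{B_Y^{-1}\Lambda}^{12}}{W^0(B_Y^{-1}\Lambda)^5}\dd\pi
 \lesssim L^\eps\sum_J\int\frac{\|\phi_J^0\|_{B_Y^{-1}\Lambda}^{12}}{W_J(B_Y^{-1}\Lambda)^5}\dd\pi+T^{-10}.
\]
We have $\det B_Y\in[1/2,2]$ and $\|B_Y^{\pm1}\|\lesssim T^2$, so $B_Y^{\pm1}X_m\subseteq X_{2m}$. Integrate the last inequality over $\Lambda\in X_{2m}$. The invariance of $\mathrm d\Lambda$ gives
\[
 \int_{X_m}\Big\|\sum_J\phi_J^0\Big\|_\Lambda^{12}W_I^{-5}\dd\Lambda
 \lesssim L^\eps\sum_J\int_{X_{4m}}\|\phi_J^0\|_\Lambda^{12}\,W_J^{-5}\dd\Lambda+T^{-10}.
\]
By \eqref{eq:far}, we can restore $\phi_J^1$ on both sides. Hence
\[
 E_m(I)\lesssim L^\eps\sum_JE_{4m}(J)+L^CT^2|I|/\lambda+T^{-10}.
\]
Iterate this through the $O(1/\eps)$ generations and apply \eqref{eq:stop}. The factors $L^\eps$ have product at most $L^C$, and the lengths in each generation have sum $O(1)$. Thus $E_m(I_0)\lesssim L^CT^2/\lambda$.
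\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
\textbf{Step 1.} Removing the suprema. Put $r=1/\lambda$. For fixed $\Lambda$ and $x$, consider the function
\[
 B\longmapsto S\phi(B\Lambda,Bx)=\sum_{\xi\in\Lambda^*}\phi(B^{-\mathsf T}\xi)e(\xi\cdot x).
\]
Differentiating along $B\mapsto\exp(sY)B$ replaces $\phi$ by a combination of the functions $\xi_i\partial_j\phi$. Each $\lambda^{-1}\xi_i\partial_j\phi$ is a sum of two arc functions with the same $f$ and $I_0$. Apply the Sobolev inequality on $\cB_r$, followed by the elementary bound
\[
 \sup|F|^{12}\lesssim\lambda\int\big(|F|^{12}+|F'/\lambda|^{12}\big)
\]
in the variable $\log t$. We obtain $O(1)$ such arc functions $\phi_i$ for which
\[
 S^*\phi(\cL)\lesssim\avg_{B\in\cB_r}
 \Big(\lambda\sum_i\int_T^{2T}\sup_x|S\phi_i(t^{-1}B\cL,x)|^{12}\frac{\mathrm dt}t\Big)^{1/12}.
\]
Let $N(\cL)=\#\{\xi\in T\cL^*:0<|\xi|\leqslant C\lambda\}$. All frequencies of $S\phi_i$ have $\xi_2>0$, so the trigonometric polynomial $S\phi_i(t^{-1}B\cL,\cdot)^6$ has at most $N(\cL)$ terms. By Cauchy--Schwarz,
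\[
 \sup_x|S\phi_i(t^{-1}B\cL,x)|^{12}\leqslant N(\cL)\,\|\phi_i\|_{t^{-1}B\cL}^{12}.
\]
For $\cL\in\supp\nu$, the lattice $t^{-1}B\cL$ belongs to $X_4$. Lemma~\ref{lem:weights}(2) therefore gives
\begin{equation}\label{eq:pointwise}
 S^*\phi(\cL)\lesssim N(\cL)^{1/12}\,W(T^{-1}\cL)^{5/12}\avg_{B\in\cB_r}H(B\cL)^{1/12},
\end{equation}
where
\[
 H(\cL)=\lambda\sum_i\int_T^{2T}\mathbf 1_{X_4}(t^{-1}\cL)\,
 \|\phi_i\|_{t^{-1}\cL}^{12}\,W(t^{-1}\cL)^{-5}\,\frac{\mathrm dt}t.
\]

\textbf{Step 2.} Integration. Proposition~\ref{prop:moment} gives $\int_{\cX}H\dd\cL\lesssim L^CT^2$. Since $\nu$ is $r$-spread,
\[
 \int H^{1/6}\dd\nu_r\lesssim\Big(\int_{\cX}H^{1/3}\dd\cL\Big)^{1/2}\lesssim L^CT^{1/3}.
\]
Also $\int N\dd\nu\lesssim\lambda^2/T^2$ by \eqref{eq:regular}. Apply H\"older's inequality to \eqref{eq:pointwise} with exponents $12$, $12/5$ and $2$, and use Lemma~\ref{lem:weights}(3). We get
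\[
 \int S^*\phi\dd\nu\lesssim L^C(\lambda^2/T^2)^{1/12}\big(T^2/\lambda+T^{2/3}\big)^{5/12}\,T^{1/6}.
\]
Since $L=T^\eps$ and $\eps$ is arbitrary, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $l(\cL)$ be the length of a shortest nonzero vector. By \eqref{eq:siegel}, the set $\{l<y\}$ has measure $O(y^2)$. By \eqref{eq:count}, we have $D_T^*(\Omega,\cL)\lesssim T^2+T/l(\cL)$. Hence the lattices with $l<T^{-2}$ contribute $O(1)$.

Let $\nu$ be the restriction of $\mathrm d\cL$ to the remaining lattices. It is rotation invariant and satisfies the hypotheses of Proposition~\ref{prop:main}. For $T^{10/9}\leqslant\lambda\leqslant T^{13/9}$, we obtain
\[
 \int S^*\phi\dd\nu\lessapprox\lambda^{-1/4}T^{5/6}+\lambda^{1/6}T^{5/18}\leqslant T^{5/9}+T^{14/27}.
\]
Lemma~\ref{lem:reduction} with $\alpha=5/9$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
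Let $\nu$ be the distribution of $\rho_\theta\Z^2$, which is regular by Lemma~\ref{lem:circle}. By Lemma~\ref{lem:reduction}, it suffices to consider an arc function with
\begin{equation}\label{eq:range}
 T^{50/39}\leqslant\lambda\leqslant T^{53/39}.
\end{equation}

\textbf{Step 1.} Short arcs. Put $K=\lambda^{2/5}$ and cut $I_0$ into $O(K)$ intervals with $|I|,\omega(I)\leqslant1/K$. With $\chi$ as before, let
\[
 \phi_I^\sharp(\xi)=\phi_I(\xi)\,\chi\big(K(s_\xi-s_I)/2\big).
\]
The first derivative test gives $|\phi_I-\phi_I^\sharp|\lesssim M_{1,s_I}$. By Lemma~\ref{lem:M}, these differences contribute $O(K\log T)=O(T^{3/5})$ in total.

\textbf{Step 2.} Rescaling. Fix $I$ and put
\[
 \Delta z=\big(Kz_1,K^2(z_2-s_Iz_1)\big),\qquad T'=TK^{-3/2},\qquad\lambda'=\lambda K^{-2}=\lambda^{1/5}.
\]
Up to a modulation, which does not affect $S^*$, the function $\zeta\mapsto\phi_I^\sharp(\Delta^{\mathsf T}\zeta)$ is an arc function with parameters $(T',\lambda')$. Its curve is $\Delta(p(I)-p_I)$, and the normalization agrees because $T^2/(K\lambda)=T'^2/\lambda'$. By \eqref{eq:range}, we have $T'\geqslant T^{1/6}$ and $T'\leqslant\lambda'\leqslant T'^2$.

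The map $\Delta$ sends $t^{-1}\rho_\theta\Z^2$ to $(tK^{-3/2})^{-1}g\rho_\theta\Z^2$, where $g=K^{-3/2}\Delta\in\SL_2(\R)$ and $\|g\|\sim K^{1/2}=\lambda'$. By Lemma~\ref{lem:circle}, the distribution of $g\rho_\theta\Z^2$ is regular and $(1/\lambda')$-spread. The nonzero vectors of these lattices have length at least $1/\|g\|\gtrsim T'^{-2}$. Proposition~\ref{prop:main} thus gives
\[
 \int S^*\phi_I^\sharp\dd\nu\lessapprox\lambda^{1/30}K^{-5/12}\big(T^2/\lambda+T^{2/3}\big)^{5/12}.
\]

\textbf{Step 3.} Summation. Adding the $O(K)$ arcs, we obtain
\[
 \int S^*\phi\dd\nu\lessapprox T^{3/5}+\lambda^{-3/20}T^{5/6}+\lambda^{4/15}T^{5/18}.
\]
In the range \eqref{eq:range}, the second term is at most $T^{25/39}$ and the third is at most $T^{749/1170}$. Since $25/39=750/1170$, the theorem follows.
\end{proof}

\end{document}
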